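# Yang–Mills minimising sequences, reflexive sheaves, and algebraic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a vector bundle over a projective manifold has algebraic second Chern class if it carries connections of bounded Yang–Mills energy whose $(0,2)$-curvature tends to zero in $L^2$. The connections need not satisfy any equation. As an application, we show that the Hodge conjecture in codimension two is equivalent to a statement about the infimum of the Yang–Mills functional. We also show that the topological lower bound for this functional is not sharp on Kollár's hypersurfaces.

## 1 Introduction

This article concerns gauge theory on **projective manifolds**, that is, connected smooth complex projective varieties. Let $X$ be one, of dimension $n\geq2$, with a Kähler form $\omega$. Every connection $A$ on an $\mathrm{SU}(r)$-bundle $E\to X$ satisfies
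$$\|F_A\|_{L^2}^2=\frac{8\pi^2}{(n-2)!}\int_Xc_2(E)\wedge\omega^{n-2}+4\|F_A^{0,2}\|_{L^2}^2+\|\Lambda F_A\|_{L^2}^2. \tag{1.1}$$
The infimum over $A$ of the sum of the last two terms is the **Yang–Mills gap** $\operatorname{gap}(E)$. If this sum vanishes for some $A$, then $A$ is Hermitian Yang–Mills and $E$ is holomorphic. Hence $c_2(E)$ is **algebraic**, by which we mean that, modulo torsion, it is the class of an algebraic cycle with integer coefficients. This observation underlies gauge-theoretic approaches to the Hodge conjecture; see Ramadas [Ram08] and Lê [Lê08].

A basic obstacle is that for $n\geq3$ the functional is supercritical, and its infimum need not be attained. Tian [Tia00] proved that sequences of Hermitian Yang–Mills connections bubble along holomorphic cycles, and their limits extend to reflexive sheaves by Bando–Siu [BS94]. These results rest on a monotonicity formula and on $\varepsilon$-regularity, both derived from the equation. The terms of a minimising sequence satisfy no equation and are not even integrable. Petrache–Rivière [PR13] developed a theory of weak limits in real dimension five, and Păunoiu–Rivière [PăR19] constructed holomorphic structures from $W^{1,2}$ connections for $n=2$. To our knowledge it has remained open whether $\operatorname{gap}(E)=0$ forces $c_2(E)$ to be algebraic. Our main result shows that it does, and that less is needed.

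**Theorem 1.2.** *Let $X$ be a projective manifold with a Hermitian metric, let $r\in\mathbf N$, and let $\kappa>0$. There is an $\varepsilon>0$ such that the following holds. If a Hermitian vector bundle $E\to X$ of rank $r$ carries a smooth unitary connection $A$ with*
$$\|F_A\|_{L^2}\leq\kappa\quad\text{and}\quad\|F_A^{0,2}\|_{L^2}\leq\varepsilon,$$
*then $c_1(E)$ and $c_2(E)$ are algebraic.*

We deduce this from a compactness theorem. A sequence of smooth connections $A^k$ on $\mathrm{SU}(r)$-bundles $E^k$ is called **admissible** if $\|F_{A^k}\|_{L^2}$ is bounded and $\|F^{0,2}_{A^k}\|_{L^2}\to0$.

**Theorem 1.3.** *Let $(A^k)$ be an admissible sequence over a projective manifold $X$ of dimension $n\geq3$. There are a reflexive coherent sheaf $\mathscr E$ of rank $r$ with trivial determinant and an algebraic cycle $T$ of codimension two such that, along a subsequence,*
$$c_2(E^k)=c_2(\mathscr E)+[T]\quad\text{in }H^4(X,\mathbf R).$$

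**Remark 1.4.** The sheaf $\mathscr E$ is the weak limit of the connections, in the sense of Proposition 5.1. The cycle $T$ counts the instanton charge which bubbles off on the surfaces in $X$; see Proposition 7.2. We make no assertion about torsion classes or non-projective manifolds, and $\varepsilon$ is not effective.

The proof uses no $\varepsilon$-regularity on $X$. We restrict to curves and surfaces, where Uhlenbeck's theory applies, and reassemble the resulting holomorphic bundles by algebraic means. The use of separate meromorphy for such a purpose goes back to Uhlenbeck–Yau [UY86] and Shiffman [Shi86], and slicing is central to [BS94] and [PR13]. The limiting metric on $\mathscr E$ is very rough, but Donaldson's Bott–Chern form [Don85] turns out to be integrable. For limits of the Yang–Mills flow, Bott–Chern forms were used in a related way by Sibley–Wentworth [SW15]. Finally, we identify $T$ by the slicing method of White [Whi99] and Ambrosio–Kirchheim [AK00].

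Theorem 1.2 yields a variational description of the algebraic classes.

**Theorem 1.5.** *Let $X\subset\mathbf P^N$ be a projective manifold with a Kähler form $\omega$.*

1. *If $E$ is an $\mathrm{SU}(r)$-bundle with $\operatorname{gap}(E)=0$, then $c_2(E)$ is algebraic.*
2. *If $[\omega]$ is the hyperplane class, then the classes $c_2(E)$ of such bundles span the same subspace of $H^4(X,\mathbf Q)$ as the algebraic classes.*

*In particular, in the situation of (2) the Hodge conjecture holds for $H^4(X,\mathbf Q)$ if and only if the Hodge classes are spanned by second Chern classes of bundles with zero gap.*

For $n=2$ the gap vanishes whenever $c_2(E)\geq0$, because one can graft concentrated instantons into the trivial connection. In higher dimension the situation is different.

**Example 1.6.** Let $X\subset\mathbf P^4$ be a very general hypersurface of degree $125$. The degree identifies $H^4(X,\mathbf Z)$ with $\mathbf Z$, and every class in this group is a Hodge class. Each is the second Chern class of an $\mathrm{SU}(3)$-bundle, since $\pi_4(\mathrm{SU}(3))=0$. Kollár [Kol92] proved that every curve in $X$ has degree divisible by $5$. Therefore $\operatorname{gap}(E)>0$ whenever $5\nmid\deg c_2(E)$, for every Kähler form and however large $c_2(E)$ and the rank are.

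Theorem 1.5 does not prove new cases of the Hodge conjecture. It does show that a gauge-theoretic construction of an algebraic class may stop at approximate solutions: they never have to be corrected to exact ones.

## 2 Connections with $L^2$ curvature

**Convention 2.1.** We fix $X\subset\mathbf P^N$ and, until Section 8, use the Fubini–Study metric. A **linear curve** or **linear surface** is a transverse intersection of $X$ with a linear subspace, of dimension one or two respectively. These are connected. The letter $c$ denotes positive constants, and $c_2(A):=\frac1{8\pi^2}\operatorname{tr}(F_A\wedge F_A)$.

"Almost every" refers to Lebesgue measure on the relevant parameter space. We fix Borel representatives of all measurable objects. The conditions we impose on parameters assert the existence of elements of separable spaces satisfying Borel conditions. They define Souslin sets, so Fubini's theorem applies to them. We also use that dominant holomorphic maps pull back null sets to null sets.

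### 2.1 Weak limits

**Definition 2.2.** An **$L^2$ connection** $\mathbf A$ on a manifold $Y$ consists of a finite open cover $(U_i)$, $\mathfrak{su}(r)$-valued $1$-forms $A_i\in L^2(U_i)$, and a cocycle $g_{ij}\in W^{1,2}(U_i\cap U_j,\mathrm{SU}(r))$ with
$$A_j=g_{ij}^{-1}A_ig_{ij}+g_{ij}^{-1}dg_{ij}.$$
The cocycle defines a measurable $\mathrm{SU}(r)$-bundle $E_\infty$. A **gauge** is a local trivialisation of $E_\infty$ which differs from the given ones by $W^{1,2}$ maps to $\mathrm{SU}(r)$. We call $\mathbf A$ **regular** at a point if in some gauge near that point its connection form is in $W^{1,2}$.

In real dimension at most four, two regular gauges differ by a map in $W^{1,4}$, and the curvature $F_{\mathbf A}\in L^2_{\rm loc}$ is well defined.

**Definition 2.3.** Smooth connections $A^k$ **converge** to $\mathbf A$ if, in suitable $W^{1,2}$ trivialisations over the $U_i$, the forms $A_i^k$ are bounded in $L^2$, and $A^k_i\to A_i$ and $g^k_{ij}\to g_{ij}$ in $L^1$. If $(A^k)$ is admissible, we call $\mathbf A$ a **limit**.

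**Remark 2.4.** Limits are unique up to gauge. Indeed, a change of trivialisation satisfies $du=uA'-Au$. So the changes between two converging systems of trivialisations are bounded in $W^{1,2}$ and subconverge.

**Proposition 2.5.** *Every sequence of smooth $\mathrm{SU}(r)$-connections over $X$ with bounded energy has a convergent subsequence.*

*Proof.* Let $U$ be a coordinate ball. In the radial gauge centred at $y\in U$,
$$|A(x)|\leq c\int_0^1|F_A(tx+(1-t)y)|\,dt.$$
Square this and integrate over $(x,y)\in U\times U$, changing variables in $x$ for $t\geq\frac12$ and in $y$ for $t<\frac12$. It follows that $\|A\|_{L^2}\leq c\|F_A\|_{L^2}$ for some $y$.

Now minimise $\|A\|_{L^2}$ over all $W^{1,2}$ gauge transformations. The minimiser obeys the same bound, and satisfies $d^*A=0$ and $dA=F_A-A\wedge A$. Thus $(d+d^*)A^k$ is bounded in $L^1$, and $(A^k)$ is precompact in $L^1_{\rm loc}(U)$. Cover $X$ by finitely many such balls and shrink them slightly. The transition functions are bounded in $W^{1,2}$ as in Remark 2.4. $\square$

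### 2.2 Slicing

Let $p\colon\mathcal Y\to\mathcal P$ and $\mathrm{ev}\colon\mathcal Y\to X$ be holomorphic submersions such that $\mathrm{ev}$ embeds the fibres of $p$. Let $\mathcal Y'\subset\mathcal Y$ be open and relatively compact, and set $Y_t:=\mathcal Y'\cap p^{-1}(t)$. Examples are provided by linear curves, linear surfaces, smooth hypersurfaces of given degree, and the fibres of a local submersion.

**Proposition 2.6.** *Let $(A^k)$ be admissible and converge to $\mathbf A$. There is a function $e\in L^1(\mathcal P)$ such that for almost every $t$ a subsequence of $(A^k|_{Y_t})$ is admissible, converges to $\mathbf A|_{Y_t}$, and satisfies $\limsup\|F_{A^k}\|^2_{L^2(Y_t)}\leq e(t)$.*

*Proof.* Since $\mathrm{ev}$ is a submersion, $\int_{\mathcal P}\int_{Y_t}f\leq c\int_Xf$ for $f\geq0$, and Sobolev functions restrict to Sobolev functions on almost every $Y_t$. Pass to a subsequence for which
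$$\|A_i^k-A_i\|_{L^1},\quad\|g^k_{ij}-g_{ij}\|_{L^1},\quad\text{and}\quad\|F^{0,2}_{A^k}\|_{L^2}^2$$
are summable in $k$. The corresponding norms over $Y_t$ then tend to zero for almost every $t$. By Fatou's lemma,
$$e(t):=\liminf_k\Big(\|F_{A^k}\|^2_{L^2(Y_t)}+\sum_i\|A_i^k\|^2_{L^2(Y_t\cap U_i)}\Big)$$
is integrable. Choose a subsequence realising the lower limit. $\square$

### 2.3 Real dimension at most four

**Theorem 2.7** (Uhlenbeck [Uhl82, Uhl85], Sedlacek [Sed82]; see [Riv15, Theorem VIII.1] and [PR13, Section 1.2] for this form).

1. *On a ball of real dimension at most four, a smooth connection with $\|F_A\|_{L^2}$ sufficiently small has a gauge with $\|A\|_{W^{1,2}}\leq c\|F_A\|_{L^2}$.*
2. *On a closed manifold of real dimension at most four, a sequence of smooth connections with bounded energy subconverges to an everywhere regular $L^2$ connection.*

**Proposition 2.8.** *Let $(A^k)$ be admissible and converge to $\mathbf A$ on a Hermitian manifold $Y$ of complex dimension at most two. Set $e:=\liminf\|F_{A^k}\|_{L^2}^2$. Then $\mathbf A$ is regular outside a finite set, and everywhere if $Y$ is closed. Moreover, $F^{0,2}_{\mathbf A}=0$ and $\|F_{\mathbf A}\|_{L^2}^2\leq e$.*

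*If $Y$ is a surface, then along a subsequence*
$$c_2(A^k)\rightharpoonup c_2(\mathbf A)+\tau$$
*as measures. Here $\tau$ is a finite integral combination of Dirac masses, of total variation at most $ce$.*

*Proof.* Pass to a subsequence realising $e$ for which $|F_{A^k}|^2$ and $c_2(A^k)$ converge as measures, the former to $\mu$. Outside a finite set $\Sigma$, Theorem 2.7(1) gives local gauges in which $A^k$ converges weakly in $W^{1,2}$. Together with Remark 2.4 and Theorem 2.7(2), this proves the first paragraph.

In these gauges the Chern–Simons forms converge as distributions. Hence $\tau$ is supported in $\Sigma$, and $|\tau|\leq c\mu$.

Let $x\in\Sigma$. Since $\mu(B_{2\rho}(x)\setminus B_\rho(x))\to0$ as $\rho\to0$, Fatou's lemma gives arbitrarily small radii $\rho$ for which $\mu(\partial B_\rho)=0$ and $\liminf_k\rho\int_{\partial B_\rho}|F_{A^k}|^2$ is arbitrarily small. Modulo $\mathbf Z$, the integral $\int_{B_\rho}c_2(A^k)$ is the Chern–Simons invariant of $A^k|_{\partial B_\rho}$. On $S^3$, connections whose curvature tends to zero in $L^2$ converge weakly in $W^{1,2}$, up to gauge, to the trivial one [Uhl82]. So their Chern–Simons invariants tend to zero in $\mathbf R/\mathbf Z$. Thus $\tau(\{x\})$ is arbitrarily close to an integer. $\square$

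## 3 Holomorphic structures on curves and surfaces

A local section $s\in L^2_{\rm loc}$ of $E_\infty$ is **weakly holomorphic** if $\bar\partial s+A^{0,1}s=0$ as distributions. Mollification shows that this condition is independent of the gauge. It also shows that the condition passes to almost every slice $Y_t$ of Section 2.2.

**Lemma 3.1.** *Let $P$ be a first order operator with smooth coefficients and injective symbol on a ball in $\mathbf R^4$. Let $b\in L^4$ and $2\leq q<4$. If $v\in L^2$ and $Pv+bv\in L^q$, then $v\in W^{1,q}_{\rm loc}$. The interior estimate is uniform for $\|b\|_{L^4}$ small.*

*Proof.* For $1<p<4$, multiplication by $b$ maps $W^{1,p}$ to $L^p$ with norm at most $c\|b\|_{L^4}$. On small balls its composition with a parametrix of $P$ is therefore a contraction. Start from $v\in W^{1,4/3}_{\rm loc}$ and bootstrap with cut-off functions. $\square$

For surfaces, the next result is essentially [PăR19, Theorem 1.1]. We give a short proof of the version we need, using peak sections as in [Tia90].

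**Proposition 3.2.** *Let $\mathbf A$ be a limit on a smooth projective curve or surface $Y$. Near every point, in a regular gauge with connection form $B$, there is a matrix function $G$ with*
$$\bar\partial G+B^{0,1}G=0\quad\text{and}\quad\det G=1.$$
*On a curve, $G^{\pm1}\in W^{2,2}$. On a surface, $G^{\pm1}\in W^{2,q}$ for all $q<2$.*

*Proof.* On a curve $B\in L^p$ for all $p<\infty$, and $G$ is obtained from the Cauchy transform by the contraction principle. Suppose that $Y$ is a surface.

**Step 1.** *Solving the $\bar\partial$-equation.*

Let $D:=\bar\partial_{\mathbf A}+\bar\partial_{\mathbf A}^*$ act on forms with values in $E_\infty\otimes\mathcal O(m)$, and let $\xi\in W^{1,2}$ be a $(0,1)$-form. The curvature of $\mathcal O(m)$ is self-dual, so it drops out of the Weitzenböck formula for $\xi$. Comparing $\nabla^{1,0}\xi$ with $\nabla^{0,1}\xi$ gives a second inequality. With $R:=\int(1+|F_{\mathbf A}|)|\xi|^2$, the two read
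$$2\|D\xi\|^2\geq\|\nabla\xi\|^2-cR\quad\text{and}\quad\|\nabla\xi\|^2\geq c^{-1}m\|\xi\|^2-cR.$$
Both hold for $W^{1,2}$ connections by local approximation.

Split $|F_{\mathbf A}|$ into a bounded part and a part which is small in $L^2$. The inequalities of Kato and Sobolev then give $R\leq\delta\|\nabla\xi\|^2+c_\delta\|\xi\|^2$ for every $\delta>0$. Hence, for large $m$,
$$\|\nabla\xi\|^2+m\|\xi\|^2\leq c\|D\xi\|^2. \tag{3.3}$$

Given a section $\tilde s\in W^{1,2}$, use (3.3) to solve $D^2\xi=\bar\partial_{\mathbf A}\tilde s$ weakly. Write $D\xi=(v_0,v_2)$, which lies in $W^{1,2}$ by Lemma 3.1. Then $\bar\partial_{\mathbf A}(\tilde s-v_0)=\bar\partial_{\mathbf A}^*v_2$. The two sides are orthogonal because $F^{0,2}_{\mathbf A}=0$, so both vanish. Thus $\tilde s-v_0$ is weakly holomorphic, and $\|v_0\|^2\leq cm^{-1}\|\bar\partial_{\mathbf A}\tilde s\|^2$.

**Step 2.** *Construction of $G$.*

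Choose coordinates $z$ centred at the given point, and a holomorphic frame $\mathbf e$ of $\mathcal O(1)$ with $-\log|\mathbf e|$ comparable to $|z|^2$. Apply Step 1 to the columns of $\chi\mathbf e^m\mathbf 1$, where $\chi$ is a fixed cut-off function. Since $B\in L^4$, Hölder's inequality gives $\|\bar\partial_{\mathbf A}\tilde s\|^2=o(m^{-1})$. Hence $\|v_0\|^2=o(m^{-2})$.

Divide the corrected sections by $\mathbf e^m$ and rescale the ball of radius $m^{-1/2}$ to unit size. We obtain solutions of $\bar\partial G_m+B_m^{0,1}G_m=0$ with $\|B_m\|_{L^4}\to0$ and $G_m\to\mathbf 1$ in $L^2$. By Lemma 3.1 the convergence holds in $L^p_{\rm loc}$ for all $p<\infty$. As $\operatorname{tr}B=0$, the function $\det G_m$ is holomorphic. It tends to $1$, so it does not vanish near the origin for large $m$. Divide the first column by it to obtain $G$.

Lemma 3.1 gives $G\in W^{1,q}$ for all $q<4$. Then $B^{0,1}G\in W^{1,q}$ and $G\in W^{2,q}$ for all $q<2$. The same holds for the adjugate matrix $G^{-1}$. $\square$

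A section $s$ is weakly holomorphic if and only if $G^{-1}s$ is holomorphic. So the weakly holomorphic sections form a holomorphic, hence algebraic, vector bundle $\mathscr E_Y$ with trivial determinant. Its fibre at almost every $y\in Y$ is identified with that of $E_\infty$, by taking approximate limits. A measurable section of $E_\infty$ is **meromorphic on $Y$** if it agrees almost everywhere on $Y$ with a meromorphic section of $\mathscr E_Y$.

**Proposition 3.4.** *Let $\mathbf A$ be a limit on a smooth surface $S\subset\mathbf P^N$, and let $d\geq1$. For almost every section $C$ of $S$ by a hypersurface of degree $d$, we have $\mathscr E_S|_C=\mathscr E_C$. At almost every point of $C$ this is compatible with the identifications with $E_\infty$.*

*Proof.* By Proposition 2.6, $\mathbf A|_C$ is a limit for almost every $C$. Cover $S$ by finitely many frames $G$. Their restrictions to almost every $C$ are weakly holomorphic and have determinant one. $\square$

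## 4 Meromorphic frames

### 4.1 A rationality criterion

We call a measurable function **rational** if it agrees almost everywhere with a rational function. The following is an elementary algebraic counterpart of the theorem of Shiffman used in [UY86].

**Lemma 4.1.** *Let $Y$ be a projective manifold and $f\colon Y\to\mathbf P^n$ a finite surjective morphism. A measurable function $\varphi$ on $Y$ which is rational on $f^{-1}(\ell)$ for almost every line $\ell$ is rational. The same holds for maps to Grassmannians.*

*Proof.* Suppose first that $Y=\mathbf P^n$. In suitable affine coordinates $\varphi$ is rational on almost every line parallel to an axis. By induction, $\varphi(y,z)$ is rational in $y\in\mathbf C^{n-1}$ for almost every $z\in\mathbf C$.

Let $\delta$ be minimal such that $\varphi(y,\cdot)$ has degree at most $\delta$ for a set of $y$ of positive measure. This condition says that the functions $z^j$ and $z^j\varphi(y,z)$, $0\leq j\leq\delta$, are linearly dependent. Equivalently, the determinant of their values at almost every $(2\delta+2)$-tuple of points vanishes. That determinant is rational in $y$, so it vanishes for almost every $y$.

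Hence the degree is exactly $\delta$ for almost every $y$, and the linear relation is unique up to scale. Evaluating at $2\delta+1$ generic points $z$ and applying Cramer's rule shows that its coefficients can be taken rational in $y$. Thus $\varphi$ is rational.

In general, let $\theta$ be a primitive element of $\mathbf C(Y)$ over $\mathbf C(\mathbf P^n)$. The fibrewise traces of $\theta^j\varphi$, $0\leq j<\deg f$, are rational by the first case. They determine $\varphi$ through a Vandermonde system.

For Grassmannians, apply this first to the indicator functions of the zero sets of the Plücker coordinates, and then to the ratios of these coordinates. $\square$

Choosing $f$ to be a generic linear projection shows that a function which is rational on almost every linear curve is rational.

### 4.2 Construction of the frame

A generic tuple $a=(a_1,\dots,a_n)$ of linear forms defines a rational map $\pi_a\colon X\dashrightarrow\mathbf P^{n-1}$ with finitely many base points. Its generic fibre $C_t$ is a linear curve, and the preimage $S_\ell$ of a generic line $\ell$ is a linear surface.

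Two tuples $a$ and $a'$ are **adjacent** if they differ in one entry. The $n+1$ forms involved then generically define a finite morphism $f\colon X\to\mathbf P^n$. We call preimages of lines under $f$ **$f$-lines**. A generic $f$-line lies in one surface $S_\ell$ for $a$ and in one for $a'$.

**Proposition 4.2.** *Let $\mathbf A$ be a limit on $X$. There is a measurable frame of $E_\infty$ which is meromorphic on almost every linear curve.*

*Denote its span over $\mathbf C(X)$ by $V$, and suppose that $n\geq3$. For almost every $a$ there is an algebraic vector bundle $Q_a$ on a Zariski open subset of $X$, whose space of rational sections is $V$, such that*
$$Q_a|_{C_t}=\mathscr E_{C_t}\quad\text{away from the base points, for almost every }t.$$

*Proof.* For $n\leq2$ take a meromorphic frame of $\mathscr E_X$ and use Proposition 3.4. For $n\geq3$ we argue by induction, in four steps.

**Step 1.** *There are $m$ and $d$ such that, for almost every linear curve $C$,*
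$$\mathscr E_C(m)\text{ is globally generated},\quad H^1(\mathscr E_C(m))=0,\quad\text{and}\quad H^0(\mathscr E_C(m-d))=0. \tag{4.3}$$

Each $\mathscr E_C$ satisfies (4.3) for some $(m,d)$. So for one such pair it holds on a set of positive measure in the space of tuples of $n-1$ linear forms.

Fix all entries of a tuple but one. For almost every choice, they cut out a surface $S$ carrying a bundle $\mathscr E_S$. By Proposition 3.4 and semicontinuity, (4.3) is then, up to a null set, a Zariski open condition on the remaining entry. Thus the indicator function of (4.3) is essentially independent of each entry, and hence essentially constant.

**Step 2.** *Choice of a hypersurface.*

For almost every hypersurface section $D\subset X$ of degree $d$, the restriction $\mathbf A|_D$ is a limit. By Proposition 3.4 and Fubini's theorem, almost every $D$ also has the following two properties.

- For almost every linear surface $S$ we have $\mathscr E_S|_{S\cap D}=\mathscr E_{S\cap D}$.
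- For almost every pair $C\subset S$ of a linear curve and a linear surface, the identifications of $\mathscr E_C$, $\mathscr E_S$ and $\mathscr E_{S\cap D}$ with $E_\infty$ are defined and agree at every point of $C\cap D$.

Fix such a $D$. Its linear curves are the intersections $S\cap D$. By induction there is a frame $\sigma$ of $E_\infty|_D$ which is meromorphic on almost all of them.

**Step 3.** *Construction of $Q_a$.*

For almost every $a$, the divisor $D$ avoids the base points, and the properties in Steps 1 and 2 hold for almost every $\ell$ and $t\in\ell$. Set
$$\mathscr B:=(\pi_a|_D)_*\big(\mathcal O_D(m)^{\oplus r}\big)\quad\text{and}\quad W_t:=H^0(\mathscr E_{C_t}(m)).$$
By (4.3) and Riemann–Roch, $\dim W_t$ is essentially constant. Evaluate sections at the points of $C_t\cap D$ and express the values in the frame $\sigma$. By the last condition in (4.3), this embeds $W_t$ into the fibre $\mathscr B_t$. For almost every $x\in X$, define
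$$N_x:=\ker\big(W_{\pi_a(x)}\to(E_\infty\otimes\mathcal O(m))_x\big).$$
After trivialising $\mathscr B$ over a Zariski open set, $W$ and $N$ are measurable maps to Grassmannians.

Over almost every line $\ell$, all these data come from the algebraic bundle $\mathscr E_{S_\ell}$ and from the meromorphic frame $\sigma$ of its restriction to $S_\ell\cap D$. Hence $W$ is rational on $\ell$ and $N$ is rational on $S_\ell$. By Lemma 4.1, $W$ is rational on $\mathbf P^{n-1}$ and $N$ is rational on $X$.

The indeterminacy locus of $N$ has codimension at least two. It therefore meets a generic fibre $C_t$ at most in base points. On the open set where $\pi_a$, $W$ and $N$ are regular, define
$$Q_a:=(\pi_a^*W/N)\otimes\mathcal O(-m).$$
Evaluation identifies $Q_a$ with $E_\infty$ almost everywhere. Since $\mathscr E_{C_t}(m)$ is globally generated, it identifies $Q_a|_{C_t}$ with $\mathscr E_{C_t}$ away from the base points. The rational sections of $Q_a$ form an $r$-dimensional $\mathbf C(X)$-vector space $V_a$ of measurable sections of $E_\infty$. Each of them is meromorphic on almost every $S_\ell$.

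**Step 4.** *The space $V_a$ is essentially independent of $a$.*

Consider almost any adjacent pair $(a,a')$. By Proposition 3.4, bases of $V_a$ and of $V_{a'}$ are meromorphic frames on almost every $f$-line. By Lemma 4.1 they differ by a rational matrix, so $V_a=V_{a'}$.

Changing one entry at a time gives $V_a=V_b$ for almost every pair $(a,b)$. Hence there is one space $V$ with $V_a=V$ for almost every $a$. Its elements are meromorphic on $C_t$ for almost every $(a,t)$, that is, on almost every linear curve. $\square$

## 5 The limiting sheaf

From now on $n\geq3$, and $(A^k)$ is an admissible sequence on $X$ converging to $\mathbf A$.

**Proposition 5.1.** *There are a reflexive coherent sheaf $\mathscr E$ on $X$ and a measurable isomorphism $\Phi\colon\mathscr E\to E_\infty$ which restricts to a holomorphic isomorphism $\mathscr E|_Y\to\mathscr E_Y$ for almost every linear curve and almost every linear surface $Y$. The volume form of $E_\infty$ trivialises $\det\mathscr E$.*

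*Proof.* Use the frame of Proposition 4.2 to identify $V$ with $\mathbf C(X)^r$. A prime divisor $\Gamma$ is **$a$-horizontal** if $\pi_a|_\Gamma$ is dominant. For such $\Gamma$, the bundle $Q_a$ defines an $\mathcal O_{X,\Gamma}$-lattice $L_{a,\Gamma}\subset V$. It differs from $\mathcal O_{X,\Gamma}^r$ only for $\Gamma$ in a finite set $\Delta_a$. These data are determined by the bundles $\mathscr E_{C_t}$, so they depend measurably on $a$.

**Step 1.** *For almost every adjacent pair, $L_{a,\Gamma}=L_{a',\Gamma}$ whenever $\Gamma$ is horizontal for both.*

For almost every $\ell$, the birational identification of $Q_a|_{S_\ell}$ with $\mathscr E_{S_\ell}$ is an isomorphism on almost every fibre $C_t$, away from the base points. So it is an isomorphism at the generic point of every curve in $S_\ell$ which dominates $\ell$.

The points $t$ for which $\Gamma$ contains a component of $C_t$ form a set of codimension at least two. Thus, for generic $\ell$, every component of $\Gamma\cap S_\ell$ dominates $\ell$. By Proposition 3.4, $Q_a|_C=\mathscr E_C$ at the points of $C\cap\Gamma$ for almost every $f$-line $C$.

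The same holds for $a'$. Hence neither the matrix relating the two lattices nor its inverse has a pole along $\Gamma$.

**Step 2.** *Construction of $\mathscr E$.*

Being $a'$-horizontal is a Zariski open condition on the new entry of $a'$. For $\Gamma\in\Delta_a$ it holds when $a'=a$. By Step 1 and symmetry, $\Delta_a=\Delta_{a'}$, with the same lattices, for almost every adjacent pair. As in Step 4 above, these data agree with a fixed set $\Delta$ and fixed lattices $L_\Gamma$ for almost every $a$.

Set $L_\Gamma:=\mathcal O^r_{X,\Gamma}$ for $\Gamma\notin\Delta$, and define
$$\mathscr E(U):=\{s\in V:s\in L_\Gamma\text{ for every }\Gamma\text{ meeting }U\}.$$
This is a reflexive coherent sheaf. It is locally free outside a subset of codimension at least three, which generic linear curves and surfaces avoid. The inclusion of $V$ into the measurable sections of $E_\infty$ defines $\Phi$.

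**Step 3.** *Restriction to curves and surfaces.*

For almost every $a$, the sheaves $\mathscr E$ and $Q_a$ agree along every horizontal divisor. Hence $\mathscr E|_{C_t}=\mathscr E_{C_t}$ away from the base points for almost every $t$. Given the curve, the base points form a generic hyperplane section of it, and two such sections are disjoint. So $\mathscr E|_C=\mathscr E_C$ for almost every linear curve $C$.

On almost every linear surface $S$, the map $\Phi\colon\mathscr E|_S\to\mathscr E_S$ is an isomorphism on almost every hyperplane section. It is rational by Lemma 4.1. Neither it nor its inverse has a polar divisor, so it is an isomorphism. The same argument on $X$ applies to the pull-back of the volume form. $\square$

## 6 Chern–Weil theory for the limiting metric

Let $X^\circ$ be the locus where $\mathscr E$ is locally free. Let $h$ be the measurable metric on $\mathscr E$ induced by $\Phi$. Choose a smooth metric $h_0$ on $\mathscr E|_{X^\circ}$ with $\det h_0=\det h$, and write $\partial_0$ and $F_0$ for the $(1,0)$-part and the curvature of its Chern connection. Then
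$$h=h_0e^\eta,$$
with $\eta$ measurable, trace-free and self-adjoint. We do not know that $h$ is locally integrable, so all estimates on $X$ will be made in terms of $\eta$.

### 6.1 Estimate of $\eta$

**Proposition 6.1.** *We have $\eta\in L^2_{\rm loc}(X^\circ)$.*

*Proof.* Choose sections $\sigma_j$ generating $\mathscr E(m)$ and set $\varphi:=\log\sum_j|\sigma_j|_h^2$. Locally on $X^\circ$ we have $h\leq ce^\varphi h_0$. As $\operatorname{tr}\eta=0$, this gives $|\eta|\leq c(1+|\varphi|)$.

On almost every linear curve $C$, Proposition 3.2 gives $\varphi\in W^{2,2}(C)$, and
$$i\partial\bar\partial\varphi\geq-c(1+|F_{\mathbf A|_C}|)\,\omega.$$
The left-hand side has integral zero, so its $L^1$-norm is at most $c(1+\|F_{\mathbf A|_C}\|_{L^2})$. The Green's function of $C$ is square integrable. Hence
$$\int_{C\times C}|\varphi(x)-\varphi(y)|^2\leq c\big(1+\|F_{\mathbf A|_C}\|_{L^2}^2\big),$$
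locally uniformly in $C$. By Propositions 2.6 and 2.8, the right-hand side is locally integrable in $C$.

By Bertini's theorem every point of $X$ lies on a linear curve. The map $(C,x,y)\mapsto(x,y)$ is a submersion where $x\neq y$. So every point has a neighbourhood $U$ such that $\varphi(x)-\varphi(y)\in L^2(U\times U')$ for some non-empty open set $U'$. Fixing a suitable $y$ gives $\varphi\in L^2(U)$. $\square$

### 6.2 The Bott–Chern form

Wherever $\eta$ is weakly differentiable, define, for $0\leq t\leq1$,
$$\psi_t:=e^{-t\eta}\partial_0e^{t\eta},\qquad\gamma_t:=i\operatorname{tr}(\psi_t\wedge\bar\partial\eta),\qquad\beta:=i\operatorname{tr}(\eta F_0)+\int_0^1\gamma_t\,dt. \tag{6.2}$$
In an orthonormal eigenbasis of $\eta$, with eigenvalues $\eta_j$,
$$\gamma_t=\sum_{j,l}\Big(\int_0^te^{u(\eta_l-\eta_j)}du\Big)\,i\,(\partial_0\eta)_{jl}\wedge\overline{(\partial_0\eta)_{jl}}.$$
Since $\int_0^1e^{ux}du\geq(1+|x|)^{-1}$, we obtain
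$$0\leq\gamma_t\leq\gamma_1\quad\text{and}\quad|\nabla\eta|^2\leq c(1+|\eta|)|\gamma_1|. \tag{6.3}$$
The same holds after restriction to any complex submanifold.

**Proposition 6.4.** *Let $S$ be a linear surface as in Proposition 5.1, and let $F_h$ be the curvature of $\mathbf A|_S$, transported to $\mathscr E|_S$. On $S$, as currents,*
$$\gamma_1=i\operatorname{tr}\big(\eta(F_h-F_0)\big)+\tfrac i2\partial\bar\partial|\eta|^2, \tag{6.5}$$
$$c_2(\mathbf A|_S)=\frac{1}{8\pi^2}\operatorname{tr}F_0^2+\frac i{4\pi^2}\partial\bar\partial\beta. \tag{6.6}$$

*Proof.* Suppose first that $h$ is smooth; this computation is due to Donaldson [Don85]. The curvature of $h_0e^{t\eta}$ is $F_t=F_0+\bar\partial\psi_t$, and $\operatorname{tr}(\eta\psi_t)=\frac t2\partial|\eta|^2$. Thus
$$i\operatorname{tr}\big(\eta(F_t-F_0)\big)=\gamma_t+\tfrac{it}2\bar\partial\partial|\eta|^2,$$
which gives (6.5). Moreover, $\frac d{dt}\operatorname{tr}F_t^2=2\bar\partial\partial\operatorname{tr}(\eta F_t)$. Integrating, and writing $\psi:=\psi_1$, we get
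$$2i\partial\bar\partial\beta=\operatorname{tr}F_1^2-\operatorname{tr}F_0^2=\bar\partial\operatorname{tr}\big(\psi\wedge(2F_0+\bar\partial\psi)\big).$$

In our situation, locally $h=G^*G$ with $G$ as in Proposition 3.2, and $F_h=G^{-1}F_BG=F_0+\bar\partial\psi$. Mollify $h$. The determinants stay bounded below, because $\det^{1/r}$ is concave. So the mollified metrics and their inverses converge in every $L^p$ with $p<\infty$. Their first derivatives converge in $L^q$ for $q<4$, and their second derivatives in $L^q$ for $q<2$. This suffices to pass to the limit in (6.5) and in
$$2i\partial\bar\partial\beta=\bar\partial\operatorname{tr}\big(\psi\wedge(2F_0+\bar\partial\psi)\big).$$

It remains to show that $\bar\partial\operatorname{tr}(\psi\wedge\bar\partial\psi)=\operatorname{tr}(\bar\partial\psi\wedge\bar\partial\psi)$. The $(1,0)$-form $\tilde\psi:=G\psi G^{-1}$ lies in $L^2$ and satisfies
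$$\bar\partial_B\tilde\psi=F_B-GF_0G^{-1}\in L^2.$$
Applying Lemma 3.1 to each of its coefficients gives $\tilde\psi\in W^{1,2}_{\rm loc}$. Approximate $\tilde\psi$ and $B$ in $W^{1,2}$ by smooth forms and use $F_B^{0,2}=0$. This yields
$$\bar\partial\operatorname{tr}(\tilde\psi\wedge\bar\partial_B\tilde\psi)=\operatorname{tr}(\bar\partial_B\tilde\psi\wedge\bar\partial_B\tilde\psi),$$
which is the required identity. $\square$

### 6.3 Integrability of $\beta$

Write $\mathrm{vol}$ for the standard volume form on $\mathbf C^{n-2}$.

**Lemma 6.7.** *Every point of $X^\circ$ has a neighbourhood $U$ and finitely many holomorphic submersions $p_\nu$ to $\mathbf C^{n-2}$, defined near $\overline U$, such that:*

- *almost every fibre of $p_\nu$ is an open subset of a linear surface as in Proposition 5.1, and*
- *the forms $p_\nu^*\mathrm{vol}$ span $\Lambda^{n-2,n-2}T^*X$ at every point of $U$.*

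*Proof.* The forms $i\alpha_1\wedge\bar\alpha_1\wedge\dots\wedge i\alpha_{n-2}\wedge\bar\alpha_{n-2}$, with $\alpha_j$ of type $(1,0)$, span $\Lambda^{n-2,n-2}$. At the given point, each non-zero form of this kind equals $p^*\mathrm{vol}$ for a linear projection $p$. Choose a basis of such forms and perturb the projections generically. $\square$

In particular, the tangent planes to the fibres of the $p_\nu$ span $TX$.

**Proposition 6.8.** *We have $\eta\in W^{1,1}_{\rm loc}(X^\circ)$ and $\beta\in L^1_{\rm loc}(X^\circ)$.*

*Proof.* Let $p$ be one of the $p_\nu$, set $U_w:=U\cap p^{-1}(w)$, and let $0\leq\chi\in C_c^\infty(U)$. Since $\eta$ is also self-adjoint for $h$, we have $|\operatorname{tr}(\eta F_h)|\leq|\eta||F_{\mathbf A|_{U_w}}|$. So (6.5) gives
$$\int_{U_w}\chi\,\gamma_1\wedge\omega\leq c\int_{U_w}\big(1+|\eta|^2+|F_{\mathbf A|_{U_w}}|^2\big).$$
The right-hand side is integrable in $w$ by Propositions 2.6, 2.8 and 6.1.

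By (6.3), the derivatives of $\eta$ along the fibres of $p$ lie in $L^1_{\rm loc}(U)$. These directions span $TX$ as $p$ varies, so $\eta\in W^{1,1}_{\rm loc}$. Hence $\gamma_t$ is defined almost everywhere on $X^\circ$, and its restriction to almost every fibre is the form used above.

A non-negative $(1,1)$-form is controlled by its traces over a spanning set of planes. Therefore $\gamma_1\in L^1_{\rm loc}$, and (6.3) gives $\beta\in L^1_{\rm loc}$. $\square$

## 7 Conclusion of the proofs of Theorems 1.2 and 1.3

We need two results from geometric measure theory.

**Theorem 7.1.**

1. (Ambrosio–Kirchheim [AK00, Section 7, in particular Theorem 7.4].) *Let $T$ be a locally normal current of dimension $q$, and let $p$ be a Lipschitz map to $\mathbf R^q$. There is a countably $\mathcal H^q$-rectifiable set which contains the atoms of almost every slice $\langle T,p,w\rangle$.*
2. (Alexander [Ale97], extending Harvey–Shiffman [HS74].) *A closed, locally integer rectifiable current of bidimension $(q,q)$ on a complex manifold is a locally finite integral combination of analytic subvarieties.*

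After passing to a subsequence, the closed forms $c_2(A^k)$ converge as measures to a closed current $\mathfrak c$. Their components of type other than $(2,2)$ have $L^1$-norm at most $c\|F_{A^k}^{0,2}\|_{L^2}\|F_{A^k}\|_{L^2}$. So $\mathfrak c$ is of type $(2,2)$. By Proposition 6.8,
$$T:=\mathfrak c-\frac1{8\pi^2}\operatorname{tr}F_0^2-\frac i{4\pi^2}\partial\bar\partial\beta$$
is a well-defined closed real current of type $(2,2)$ on $X^\circ$.

**Proposition 7.2.** *The current $T$ is the restriction of an algebraic cycle on $X$. For $p=p_\nu$ as in Lemma 6.7, its slices are the measures $\tau$ which Proposition 2.8 attaches to the fibres of $p$.*

*Proof.* We work in a neighbourhood $U$ as in Lemma 6.7.

**Step 1.** *Computation of the slices.*

For $\chi\in C_c^\infty(U)$ set
$$u_\chi^k(w):=\int_{U_w}\chi\,c_2(A^k).$$
Since $c_2(A^k)$ is closed, $du^k_\chi=\pm p_*(d\chi\wedge c_2(A^k))$, and this is bounded in $L^1$. By Rellich's theorem we may pass to a subsequence such that, for all $\chi$ in a countable dense family, $u_\chi^k$ converges in $L^1$ and almost everywhere.

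Apply Propositions 2.6 and 2.8 to this subsequence. For almost every $w$,
$$\lim_ku^k_\chi(w)=\int_{U_w}\chi\,c_2(\mathbf A|_{U_w})+\tau_w(\chi).$$
Here $\tau_w$ is a finite integral combination of Dirac masses, whose total variation is bounded by an integrable function of $w$. Integrating over $w$ and using (6.6) gives
$$T\wedge p^*\mathrm{vol}=\int\tau_w\,dw.$$
The forms $p_\nu^*\mathrm{vol}$ span $\Lambda^{n-2,n-2}$, so $T$ has locally finite mass. Being closed, it is locally normal, and $\langle T,p,w\rangle=\tau_w$ for almost every $w$.

**Step 2.** *The current $T$ is integer rectifiable.*

By Theorem 7.1(1), each measure $T\wedge p_\nu^*\mathrm{vol}$ is concentrated on a countably $\mathcal H^{2n-4}$-rectifiable set. Hence so is $\|T\|$. A normal current with this property is given by integration over an oriented rectifiable set with a real multiplicity. Its slices carry that multiplicity, up to sign, wherever the slicing map is non-degenerate on the tangent plane [AK00, Sections 4 and 9].

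At $\|T\|$-almost every point some $p_\nu$ is non-degenerate on the tangent plane, again because the $p_\nu^*\mathrm{vol}$ span. By Step 1 the multiplicity is an integer.

**Step 3.** *The current $T$ is algebraic.*

By Theorem 7.1(2), $T$ is a holomorphic chain of dimension $n-2$ in $X^\circ$. Since $\dim(X\setminus X^\circ)\leq n-3$, the Remmert–Stein theorem shows that the closure of its support is analytic in $X$. By Chow's theorem it is algebraic. $\square$

*Proof of Theorem 1.3.* Proposition 2.5 provides a limit, to which the preceding sections apply. The classes $c_2(E^k)$ lie in a lattice in $H^4(X,\mathbf R)$ and converge to $[\mathfrak c]$, so eventually they equal $[\mathfrak c]$. By the definition of $T$,
$$[\mathfrak c]=c_2(\mathscr E)+[T]\quad\text{in }H^4(X^\circ,\mathbf R).$$
The restriction $H^4(X,\mathbf R)\to H^4(X^\circ,\mathbf R)$ is injective, because $X\setminus X^\circ$ has real codimension at least six. $\square$

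*Proof of Theorem 1.2.* Suppose the theorem fails. Then there are connections $A^k$ on bundles $E^k$ with $\|F_{A^k}\|_{L^2}\leq\kappa$ and $\|F^{0,2}_{A^k}\|_{L^2}\to0$, none of which satisfies the conclusion.

The classes $c_1(E^k)$ are bounded, so they are constant along a subsequence. Their $(0,2)$-parts tend to zero and hence vanish. By the Lefschetz theorem on $(1,1)$-classes they are algebraic. For $n\leq2$ there is nothing more to prove.

For $n\geq3$, the induced connections on $E^k\oplus(\det E^k)^{-1}$ form an admissible sequence. The Chern classes of a coherent sheaf on $X$ are algebraic. So Theorem 1.3 shows that $c_2(E^k)-c_1(E^k)^2$ is algebraic along a subsequence. Then so is $c_2(E^k)$, a contradiction. $\square$

## 8 Proof of Theorem 1.5

If $\operatorname{gap}(E)=0$, then a minimising sequence is admissible by (1.1). Thus (1) follows from Theorem 1.2.

For (2), let $H$ be the hyperplane class, and let $\mathcal S\subset H^4(X,\mathbf Q)$ be the span of the classes $c_2(E)$ with $\operatorname{gap}(E)=0$. By (1) it suffices to show that $\mathcal S$ contains every algebraic class. We use the theorem of Rekuski [Rek23]: if $\mathscr L$ is a torsion-free sheaf of rank one and $m$ is large, then the kernel of
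$$H^0(\mathscr L(m))\otimes\mathcal O_X\to\mathscr L(m)$$
is slope stable with respect to $H$.

Let $\mathscr F$ be a globally generated vector bundle of rank $\rho$. The degeneracy locus $Z$ of $\rho-1$ general sections is empty or Cohen–Macaulay of codimension two, and $[Z]=c_2(\mathscr F)$. Its ideal sheaf has homological dimension at most one. So the kernel $M$ associated with $\mathscr I_Z(m)$ is locally free.

For large $m$ the bundle $M$ is stable. By the Donaldson–Uhlenbeck–Yau theorem [Don85, UY86], $\operatorname{End}M$ carries a Hermitian Yang–Mills connection with trivial determinant. Hence $\operatorname{gap}(\operatorname{End}M)=0$. From $c_1(M)=-mH$ and $\mathrm{ch}_2(M)=[Z]-\frac12m^2H^2$ we obtain
$$c_2(\operatorname{End}M)=(\operatorname{rk}M+1)\,m^2H^2-2(\operatorname{rk}M)\,[Z].$$

Taking $Z=\emptyset$ gives $H^2\in\mathcal S$. Therefore $c_2(\mathscr F)\in\mathcal S$ for every globally generated $\mathscr F$. Sums of two very ample line bundles show that $\mathcal S$ contains all products of divisor classes. Twisting then shows that $\mathcal S$ contains $\mathrm{ch}_2$ of every algebraic vector bundle. These classes span the algebraic classes over $\mathbf Q$. $\square$
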